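\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\LT}{\mathcal{L}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator*{\avg}{avg}

\title{Exact asymptotics of lower tails in sparse random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to a factor $1+o(1)$, the probability that a sparse Erd\H{o}s--R\'enyi random graph has at most $\eta$ times the expected number of copies of a fixed graph $H$. The mean field theory of this event gives only the leading term of its logarithm. Our formula holds throughout the replica symmetric phase, for every connected $H$ and all $n^{-1/m_2(H)+\delta}\le p\le n^{-\delta}$. If $H$ is strictly $2$-balanced, the same formula holds across the critical window and in the Poisson regime below it.

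The proof shows that the local statistics of the conditioned graph solve the mean field equation to polynomial accuracy, and then improves this to an expansion to all orders.
\end{abstract}

\maketitle

\section{Introduction}
Fix a connected graph $H$ with $v$ vertices and $r\ge2$ edges. Let $X=N_H(G)$ count the copies of $H$ in a graph $G$, and let $\bar X$ be its mean when $G\sim G(n,p)$. This paper concerns the lower tail event $\LT_p(H,\eta):=\{X\le\eta\bar X\}$ for a fixed $\eta\in(0,1)$. Its probability is exponentially small, and one can ask for it at two levels of precision:
\begin{gather}
-\log\PP(\LT_p(H,\eta))=(1+o(1))\,I_n,\label{eq:log}\\
\PP(\LT_p(H,\eta))=(1+o(1))\,P_n,\label{eq:exact}
\end{gather}
with $I_n$ and $P_n$ explicit. For sums of independent random variables, \eqref{eq:log} is Cram\'er's theorem and \eqref{eq:exact} is the theorem of Bahadur and Rao \cite{BR}.

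The first level is now well understood. For constant $p$, Chatterjee and Varadhan \cite{CV} expressed $I_n$ through an entropy variational problem. Kozma and Samotij \cite{KS} extended this to all $p\gg n^{-1/m_2(H)}$, where $m_2(H)$ is the $2$-density. For strictly $2$-balanced $H$ and $p\ll n^{-1/m_2(H)}$, Janson and Warnke \cite{JW} showed that the rate is that of a Poisson variable. The critical window between these regimes was first entered by Jenssen, Perkins, Potukuchi and Simkin \cite{JPPS,JPPS2}, and Kwan and Pham \cite{KP} gave a variational formula in all of it.

For $p\to0$, the variational problem above the window is
\begin{equation}\label{eq:var}
\min\Big\{\int h(W):\ t(H,W)\le\eta\Big\},\qquad h(x):=x\log x-x+1,
\end{equation}
over graphons $W$. Let $\eta_c=\eta_c(H)$ be the least number such that the constant graphon is a minimizer for every $\eta\in(\eta_c,1)$. This interval is the \emph{replica symmetric phase}. Zhao \cite{Zhao} proved that $\eta_c<1$, and $\eta_c=0$ whenever $H$ has the Sidorenko property. For nonbipartite $H$, Chin \cite{Chin26} proved that a first order phase transition takes place at $\eta_c$. Huang and Li \cite{HL} solved \eqref{eq:var} for triangles and found $\eta_c(K_3)=0.009217\ldots$. The typical structure of the conditioned graph, again to leading order, was described by Chin \cite{Chin23,Chin26}.

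Above the window these results leave a factor $\exp(o(n^2p))$ undetermined, and much less is known about \eqref{eq:exact}. For $\eta=0$ and $p$ polynomially below the window, there are asymptotic formulas of Wormald \cite{Wor}, Stark and Wormald \cite{SW}, and Mousset, Noever, Panagiotou and Samotij \cite{MNPS}. For $\eta>0$, the closest result we know is that of Lintott, Perkins and Yap \cite{LPY}, who treat triangles with $p=o(n^{-2/3})$. In all of these ranges a typical edge lies in no copy of $H$, so the conditioning barely affects it. From the window onward, the conditioning changes the probability of every edge by a constant factor.

\subsection{Main Results}
We prove \eqref{eq:exact} throughout the replica symmetric phase. Put $M=\binom n2$ and $z=p/(1-p)$, and let $\Delta$ be the number of copies of $H$ in $K_n$ through a given edge. For $\beta\ge0$ define $\zeta$, $q$ and $\ell\ge0$ by
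\begin{equation}\label{eq:param}
\zeta=1-e^{-\beta},\qquad q=ze^{-\ell},\qquad \ell=\zeta\Delta q^{r-1}.
\end{equation}
If each copy of $H$ is penalized by a factor $e^{-\beta}$, then $q$ is the mean field prediction for the edge density. The predictions for the mean and variance of $X$ are
\[
T_0(\beta):=N_H(K_n)(1-\zeta)q^r,\qquad
\sigma^2(\beta):=-T_0'(\beta)=T_0(\beta)\Big(1+\frac{r(1-\zeta)\Delta q^{r-1}}{1+(r-1)\ell}\Big).
\]
Let $d_1,\dots,d_v$ be the degrees of $H$ and $a=\frac1r\sum_i\binom{d_i}2$. Note that $\ell$ is a polynomial in $n,q,\zeta$. We use the ring of rational functions
\[
\cR:=\mathbb Q\Big[n,\ q,\ \zeta,\ \frac1{1+a\ell},\ \frac1{1+(r-1)\ell}\Big].
\]
Given $n$ and $p$, its elements become functions of $\beta$ through \eqref{eq:param}.

\begin{theorem}\label{thm:main}
For every connected graph $H$ with at least two edges and every $\delta>0$ there is a function $T\in\cR$, computed by a finite recursion, with the following property. Fix $\eta\in(\eta_c,1)$. Suppose that $p\le n^{-\delta}$ and that either
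\begin{enumerate}
\item[(A)] $H$ is strictly $2$-balanced and $\bar X\ge n^\delta$, or
\item[(B)] $p\ge n^{-1/m_2(H)+\delta}$.
\end{enumerate}
Let $k=\lfloor\eta\bar X\rfloor$ and let $\beta$ be the smallest positive solution of $T(\beta)=k$. Then
\[
\PP(\LT_p(H,\eta))=\frac{1+o(1)}{\zeta\sigma\sqrt{2\pi}}\,\exp\Big(-\int_0^\beta\big(T(b)-k\big)\,db\Big).
\]
If $p=O(n^{-1/m_2(H)})$, then also $\PP(X=k)=(1+o(1))\,\zeta\,\PP(\LT_p(H,\eta))$. If $p=o(n^{-1/m_2(H)})$, then both conclusions hold for every $\eta\in(0,1)$.
\end{theorem}

\begin{remark}
The leading term of $T$ is $T_0$, which recovers the known logarithmic rates. For triangles the next term is given by
\begin{equation}\label{eq:triangle}
T=T_0\Big[1-\frac q{1+2\ell}\Big(3-\frac{3\zeta\ell}{1+\ell}+\frac{\zeta^2\ell(2+\ell)}2\Big)+O(q^2)\Big];
\end{equation}
see Section \ref{sec:discussion}. The number of terms needed grows as $\delta$ decreases. Above the window we have $q\sim\eta^{1/r}p$, $\ell\to\frac1r\log\frac1\eta$ and $\zeta^2\sigma^2\sim Mq\ell^2/(1+(r-1)\ell)$.
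\end{remark}

Cliques, cycles and complete bipartite graphs other than stars are strictly $2$-balanced. Even cycles and complete bipartite graphs are also Sidorenko. For these graphs the theorem therefore covers every fixed $\eta\in(0,1)$ and every polynomially small $p$ with $\bar X\ge n^\delta$. For triangles it covers all $\eta\ge0.00922$ and $n^{-1+\delta}\le p\le n^{-\delta}$.

The proof also describes the conditioned graph. The next statement sharpens the main theorem of \cite{Chin23} in our range of densities and carries it into the critical window. There $\zeta$ does not tend to zero, and a correction factor appears.

\begin{corollary}\label{cor:structure}
In the setting of Theorem \ref{thm:main}, let $G_\LT$ be $G(n,p)$ conditioned on $\LT_p(H,\eta)$. Fix a graph $F$ such that $n^{v(J)}p^{e(J)}\ge n^\delta$ for every subgraph $J\subseteq F$ with an edge. There is $c>0$ such that for every $K$, with probability $1-O(n^{-K})$,
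\[
N_F(G_\LT)=(1+O(n^{-c}))\,(1-\zeta)^{N_H(F)}\,N_F(K_n)\,q^{e(F)}.
\]
\end{corollary}

The theorem does not reach the other side of the phase transition, and it gives point probabilities only up to the window. This leaves two questions.

\begin{question}
What are the exact asymptotics of $\PP(\LT_p(H,\eta))$ for $\eta\le\eta_c$ and $p\gg n^{-1/m_2(H)}$?
\end{question}

\begin{question}
Does $\PP(X=k)\sim\zeta\,\PP(\LT_p(H,\eta))$ hold for every connected $H$ in case (B)?
\end{question}

\subsection{Proof Overview}
We tilt $G(n,p)$ by $e^{-\beta X}$, as in \cite{JPPS}. The plain tilt can undergo its phase transition before $\eta$ reaches $\eta_c$, so we cut off the penalty slightly below $k$. The known logarithmic asymptotics then control two statistics of the tilted measure, the number of edges and $X$. This is the only use of replica symmetry.

Next we show that the conditional edge probabilities, after their Poisson fluctuations are averaged out, nearly solve the mean field equation at every pair of vertices. The concentration argument is Chatterjee's \cite{Cha}. Chatterjee and Dey \cite{CD} used it to derive mean field equations for triangles in dense graphs, and the Poisson step is a form of the Chen--Stein method \cite{Chen}. The two global statistics force the solution to be close to the constant on average. A stability lemma makes this uniform, with error $n^{-c}$.

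The main step improves $n^{-c}$ to any power of $n$. The probabilities of fixed subgraphs satisfy an infinite linear system of Kirkwood--Salzburg type. We show that a centered moment with $J$ separate pendant pieces is $O(n^{-cJ})$. At each order this truncates the system to a finite one, which is triangular with diagonal entries $1$, $1+a\ell$ and $1+(r-1)\ell$. These are positive however strong the tilt is, which is why no smallness of $\ell$ is required. The strategy of feeding a rough bound into exact identities is borrowed from the loop equations of random matrix theory; see \cite{BG}.

Integrating in $\beta$ gives the partition function up to $1+o(1)$. Finally we undo the tilt with a local limit theorem. Here one has to exclude the possibility that $X$ is nearly supported on a coarse lattice, and we do so using the fluctuations of the degrees.

\subsection{Organization}
Section \ref{sec:prelim} fixes notation and proves two facts about overlapping copies. Section \ref{sec:tilt} introduces the tilted measure. Section \ref{sec:stability} treats the mean field equation, and Section \ref{sec:expansion} constructs $T$. The local limit theorem and the main results are proved in Section \ref{sec:main}. Section \ref{sec:discussion} illustrates the recursion for triangles.

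\section{Preliminaries}\label{sec:prelim}
We work under the hypotheses of Theorem \ref{thm:main}, and we always treat strictly $2$-balanced graphs under case (A). The letter $c$ denotes a positive constant that depends only on $H$ and $\delta$ and may decrease from line to line. Implicit constants may also depend on $\eta$ and on any auxiliary graph or integer that has been fixed.

Graphs on $[n]$ are identified with their edge sets, and a \emph{copy} always means a copy of $H$ in $K_n$. Let $x_f$ be the indicator that the pair $f$ is an edge of $G$. For an array $u$ indexed by pairs, write $u_S=\prod_{f\in S}u_f$. For a set $S$ of pairs, let
\[
X_S:=\#\{\text{copies }A\supseteq S:\ A\setminus S\subseteq G\}.
\]
This does not depend on the pairs in $S$. We abbreviate $X_{\{e\}}$ and $X_{\{e,f\}}$ to $X_e$ and $X_{ef}$, and sums of $X_{ef}$ run over $f\ne e$.

\begin{definition}[Densities and scales]
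The $2$-density $m_2(H)$ is the maximum of $\frac{e(J)-1}{v(J)-2}$ over subgraphs $J$ with at least three vertices. The graph $H$ is \emph{strictly $2$-balanced} if $r\ge3$ and only $J=H$ attains the maximum. Such a graph has minimum degree at least two, since deleting a leaf would not lower the ratio. Put
\[
\omega:=\min\{1,(\Delta p^{r-1})^{-1}\},\qquad N:=\omega\bar X=\min\{\bar X,Mp/r\}.
\]
In both cases of the theorem, $np\ge n^c$ and $N\ge n^c$.
\end{definition}

\begin{definition}[Rooted densities]
A \emph{rooted graph} is a fixed graph $F$ some of whose vertices, possibly none, have been placed at distinct points of $[n]$. We write $\avg_\phi$ for the average over all extensions of this placement to an injection $\phi:V(F)\to[n]$, and we put $t(F,u):=\avg_\phi u_{\phi(F)}$. We also put $\langle u\rangle_e:=\avg_{A\ni e}u_{A-e}$, the average being over copies.
\end{definition}

\begin{definition}[Free and covered copies]
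Let $O$ be a graph on a bounded subset of $[n]$, and let $e\in O$. A copy $A\ni e$ is \emph{free at $e$} over $O$ if its only vertices in $V(O)$ are the ends of $e$. Its other vertices are then called \emph{new}. The copy is \emph{covered} if $A\subseteq O$. Its \emph{weight} is $\omega p^{|A\setminus O|}$.
\end{definition}

\begin{lemma}\label{lem:weight}
The copies through $e$ have total weight $O(1)$. Those that are neither free nor covered have total weight $O(n^{-c})$. The covered ones have total weight $O(\omega)$, and $\omega=O(n^{-c})$ in case (B).
\end{lemma}
\begin{proof}
The copies that meet $O$ in a given subgraph $J\ni e$ have total weight at most a constant times
\[
\omega n^{v-v(J)}p^{r-e(J)}\lesssim\min\big\{n^{v-v(J)}p^{r-e(J)},\ (n^{v(J)-2}p^{e(J)-1})^{-1}\big\}.
\]
This is $O(1)$ if $v(J)=2$. In case (B), the second expression is $O(n^{-c})$ whenever $v(J)\ge3$. In case (A), let $J\ne H$ and $v(J)\ge3$. The first expression is nondecreasing in $p$ and the second is nonincreasing. They agree at $p=n^{-1/m_2(H)}$, where strict balance makes them a negative power of $n$.
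\end{proof}

\begin{lemma}\label{lem:nonew}
Suppose $H$ is strictly $2$-balanced and $A$ is free at $e$. Let $A'$ be a copy that contains a new vertex of $A$. If all edges of $A'$ at new vertices of $A$ belong to $A$, then $A'=A$.
\end{lemma}
\begin{proof}
Say $A'$ contains $j\ge1$ new vertices, and $i$ of its edges meet them. These edges and $e$ lie in a subgraph of $A$ on $j+2$ vertices, so $i\le m_2(H)j$. If $j<v-2$, deleting the $j$ vertices from $A'$ leaves a proper subgraph on at least three vertices. Then $r-i-1<m_2(H)(v-j-2)$, which gives $i>m_2(H)j$, a contradiction. Hence $j=v-2$ and $i\ge r-1$, so $A'\supseteq A-e$. As $H$ has no leaves, the two remaining vertices of $A'$ are the ends of $e$, and its last edge is $e$.
\end{proof}

\section{The tilted measure}\label{sec:tilt}
We use the following consequence of the known logarithmic asymptotics.

\begin{theorem}[\cite{JW,KS,KP}]\label{thm:known}
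Let $p\to0$. Suppose that $p\gg n^{-1/m_2(H)}$, or that $H$ is strictly $2$-balanced and $\bar X\to\infty$. For fixed $\eta\in(\eta_c,1)$,
\[
-\log\PP(\LT_p(H,\eta))=\min_{\eta^{1/r}\le s\le1}\big\{Mp\,h(s)+\bar Xs^rh(\eta s^{-r})\big\}+o(N).
\]
If $p=o(n^{-1/m_2(H)})$, this holds for every $\eta\in(0,1)$.
\end{theorem}

To obtain this form, pass to a subsequence on which $\gamma=\bar X/(Mp)$ converges in $[0,\infty]$. If $\gamma\to0$, the rate is $(1+o(1))h(\eta)\bar X$ by \cite{JW}. If $\gamma\to\infty$, it is asymptotic to $Mp$ times \eqref{eq:var}, by \cite[Theorem 2]{KS} and the passage to graphons in \cite[Section 2.2]{Chin26}. Otherwise \cite[Corollary 1.2]{KP} says that it is asymptotic to $Mp\min_W\{\int h(W)+\gamma\psi(t(H,W))\}$, where $\psi(t)=t\,h(\eta/t)$ for $t>\eta$ and $\psi(t)=0$ for $t\le\eta$. Since $\eta>\eta_c$, both minima may be restricted to constants.

Fix $\eta_c<\eta_0<\eta_1<\eta$, reading $\eta_c$ as $0$ if $p=o(n^{-1/m_2(H)})$. Define $\beta_1$ by $T_0(\beta_1)=\eta_1\bar X$. We have $T_0=(1+O(p))\bar Xe^{-\beta-r\ell}$, so $\beta$ and $\ell$ are bounded on $[0,\beta_1]$. On this interval $\ell\asymp\beta\Delta p^{r-1}$, and therefore
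\begin{equation}\label{eq:scales}
\beta_1\asymp\omega,\qquad q\asymp p,\qquad 1-\zeta\asymp1,\qquad \omega^2\sigma^2\asymp N.
\end{equation}

\begin{definition}[Tilted measure]
Let $\tilde X=\max\{X,\eta_0\bar X\}$. For $\beta\in[0,\beta_1]$, let $\mu$ be the probability measure with density $e^{-\beta\tilde X}/Z(p,\beta)$ with respect to $G(n,p)$. From now on $\E$ is the expectation under $\mu$, and all estimates are uniform in $\beta$.

We write $O(n^{-\infty})$ for a quantity that is $O(n^{-K})$ for every $K$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with $\mu$-probability $O(n^{-\infty})$. We write $U\prec V$ or $U=O_\prec(V)$ if, for every $\eps>0$, w.o.p.\ $|U|\le n^\eps V$. By a union bound, our estimates of this form hold simultaneously for all placements of boundedly many vertices.
\end{definition}

\begin{lemma}\label{lem:global}
For every fixed $\eps>0$, w.o.p.\ $\big||G|-Mq\big|\le\eps Mq$ and $X\ge(1-\eps)T_0(\beta)$. In particular, w.o.p.\ $X\ge\eta_0\bar X$.
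\end{lemma}
\begin{proof}
Cut $[\eta_0\bar X,\bar X]$ into a large constant number of intervals and apply Theorem \ref{thm:known} at their endpoints. Since $\beta\bar X=O(N)$, we find that $-\log Z$ is, up to $o(N)$, the minimum of
\[
Mp\,h(s)+\bar Xs^rh(\eta's^{-r})+\beta\eta'\bar X\qquad\text{over }\eta_0\le\eta'\le s^r\le1.
\]
Without the constraints, the minimum is at $\eta'=(1-\zeta)s^r$ and $s=(1+o(1))q/p$. This point is feasible, with $\eta'\ge\eta_1-o(1)$. Hence
\[
-\log Z(p,\beta)=f(p,\beta)+o(N),\qquad f(p,\beta):=\min_s\{Mp\,h(s)+\zeta\bar Xs^r\}.
\]
Because $\eta_1>\eta_0$, this remains true with the same cutoff after small constant changes of $\log p$ or $\beta/\omega$. At the minimizing $s$ we have $p\,\partial_pf=Mp(1-s)$ and $\partial_\beta f=(1-\zeta)\bar Xs^r$. Also $\E e^{\theta|G|}=(1-p+pe^\theta)^MZ(p',\beta)/Z(p,\beta)$ with $p'\sim pe^\theta$. So for small fixed $\theta>0$,
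\begin{align*}
\log\E e^{\pm\theta|G|}&=\pm\theta Mq+(O(\theta^2)+o(1))Mp,\\
\log\E e^{-\theta\omega\tilde X}&=-\theta\omega T_0+(O(\theta^2)+o(1))N.
\end{align*}
Markov's inequality gives the claims with $\tilde X$ in place of $X$. For small $\eps$, the bound $\tilde X\ge(1-\eps)T_0$ forces $\tilde X=X$.
\end{proof}

Put $w_f:=e^\ell(1-\zeta)^{X_f}$. If $B$ is disjoint from $G$ and $g\notin B$, then
\begin{equation}\label{eq:add}
X(G\cup B)=X(G)+\sum_{\emptyset\ne S\subseteq B}X_S(G),\qquad X_g(G\cup B)=\sum_{S\subseteq B}X_{S+g}(G).
\end{equation}
Comparing the probabilities of $G$ and $G\cup B$ now gives the basic identity of the paper. For $B$ of bounded size and any polynomially bounded function $Q$,
\begin{equation}\label{eq:insert}
\E\big[q^{-|B|}x_B\,Q(G)\big]=\E\Big[w_B\prod_{f\in B}(1-x_f)\prod_{S\subseteq B,\ |S|\ge2}(1-\zeta)^{X_S}\;Q(G\cup B)\Big]+O(n^{-\infty}).
\end{equation}
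The error comes only from graphs with $X(G)<\eta_0\bar X$.

The density of $\mu$ is a decreasing function of $G$. Each pair is therefore present with probability at most $p$ given all the others, and so
\begin{equation}\label{eq:dom}
\E x_B\le p^{|B|}\qquad\text{for every }B.
\end{equation}
In particular all degrees are $O_\prec(np)$. To control the other factors in \eqref{eq:insert}, put
\[
Y_e:=\omega\sum_{A\ni e}\ \prod_{f\in A-e}(x_f+p),\quad\text{so that}\quad \omega X_e\le Y_e,\quad \omega\sum_f(x_f+p)X_{ef}\le rY_e.
\]
Given a rooted graph $F$, an extension $\phi$ and a set $S\subseteq\phi(F)$, define $X^*_S$ as follows. In case (A), it counts the copies $A'$ counted by $X_S$ for which some pair of $A'\setminus S$ contains the image of a non-root vertex. In case (B), it is simply $X_S$.

\begin{lemma}\label{lem:moments}
Let $B$ and $S$ have bounded size, with $|S|\ge2$.
\begin{enumerate}
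\item[(a)] $Y_e(G\cup B)\prec1$, and $\E Y_e^j=O(N/(Mp))$ for every fixed $j\ge1$.
\item[(b)] $\omega X_S\prec n^{-c}+\omega$.
\item[(c)] If $F$ is a rooted graph and $S\subseteq F$, then $\omega\avg_\phi X^*_{\phi(S)}\prec n^{-c}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Markov's inequality it suffices to bound moments. Expand the $j$th power and choose the $j$ copies one at a time, letting $O$ consist of everything chosen or prescribed so far. By \eqref{eq:dom}, each step contributes at most a constant times the total weight of the available copies over $O$. Lemma \ref{lem:weight} now gives (a), since the first step contributes $O(\omega\Delta p^{r-1})=O(N/(Mp))$ when $B=\emptyset$. It also gives (b), since a copy containing $S$ is not free.

In (c), each step first chooses $\phi$ and then a copy. With probability $O(1/n)$ a non-root vertex lands in $O$, and then the copies have weight $O(1)$. Otherwise add $\phi(S)$ to $O$. The copies counted by $X^*_{\phi(S)}$ are not free, and in case (A) they are not covered. Their weight is thus $O(n^{-c})$.
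\end{proof}

We apply (c) in two situations. First, if $F$ has no roots and $S$ is not a copy, then $X_S=X_S^*$, because $H$ is connected. Second, suppose $\phi(F)$ contains a copy $A$ that is free at $e$ over the rest of $\phi(F)$, and that its new vertices are not roots. Lemma \ref{lem:nonew} then shows that
\begin{equation}\label{eq:star}
X_S\le X_S^*+x_e\qquad\text{whenever }S\subseteq\phi(F)\text{ meets }A-e\text{ and }S\ne A.
\end{equation}

\section{Stability of the mean field equation}\label{sec:stability}
The aim of this section is the following statement.

\begin{proposition}\label{prop:local}
If no edge of the rooted graph $F$ joins two roots, then $t(F,w)=1+O_\prec(n^{-c})$.
\end{proposition}

The individual weights $w_e$ need not be concentrated, since in the critical window $X_e$ is roughly Poisson with bounded mean. We therefore compare them with the averaged weights
\[
\hat w_e:=e^{\ell-\Lambda_e},\qquad \Lambda_e:=\ell\langle w\rangle_e.
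\]
Our tool is a version of Chatterjee's moment argument \cite{Cha}.

\begin{lemma}\label{lem:conc}
Let $D$ be polynomially bounded and let $n^{-1}\le\eps\le1$. Suppose that for every polynomially bounded $Q$,
\[
\E[DQ]=\E\avg_B\big[\alpha_BQ(G\cup B)-\alpha_B'Q(G)\big]+O(n^{-\infty}).
\]
Here the average is over an indexed family of sets of bounded size, and $\alpha_B,\alpha'_B$ are bounded random variables. If $\avg_B|\alpha_B-\alpha_B'|\prec\eps$ and $D(G\cup B)-D(G)\prec\eps$ for all $B$, then $D\prec\sqrt\eps$.
\end{lemma}
\begin{proof}
We may assume that $D$ is real. Take $Q=D^{2j-1}$ and put $y=\|D\|_{2j}$. By H\"older's inequality,
\[
y^{2j}\le n^{o(1)}\eps\big(y^{2j-1}+(y+\eps)^{2j-2}\big)+O(n^{-\infty}).
\]
Thus $y\le n^{o(1)}\sqrt\eps$ for every fixed $j$.
\end{proof}

\begin{lemma}\label{lem:replace}
\leavevmode
\begin{enumerate}
\item[(a)] Let $F$ be $K_2$, $H$, or a graph as in Corollary \ref{cor:structure}, with no roots. Then
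\[t(F,x/q)-(1-\zeta)^{N_H(F)}t(F,w)\prec n^{-c}.\]
\item[(b)] If no edge of $F$ joins two roots, then $t(F,w)-t(F,\hat w)\prec n^{-c}$.
\item[(c)] Let $\beta\asymp\omega$, and let $\vartheta\in\mathbb C$ be bounded with $|1-\vartheta\zeta|\le1$. Then
\[\avg_e\big[(1-\vartheta\zeta)^{X_e}-e^{-\vartheta\Lambda_e}\big]\prec\ell n^{-c}.\]
\item[(d)] For every pair $e$, we have $\zeta X_e-\Lambda_e\prec n^{-c}+\sqrt\omega$.
\end{enumerate}
\end{lemma}
\begin{proof}
Adding a pair $f$ to $G$ changes the array $w$ by $O(\zeta\sum_gX_{fg})=O(Y_f/p)$ in total. In each average $t(F,\cdot)$ or $\langle\cdot\rangle_e$ above, a given pair occurs in an $O(1/n)$ fraction of the terms. By Lemma \ref{lem:moments}(a), adding boundedly many pairs therefore changes each of
\begin{equation}\label{eq:lip}
t(F,w),\quad \langle w\rangle_e,\quad \hat w_e\qquad\text{by }O_\prec(1/(np)).
\end{equation}
We now check the hypotheses of Lemma \ref{lem:conc} in each case.

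(a) Apply \eqref{eq:insert} with $B=\phi(F)$. The sets $S$ that are copies have $X_S=1$ and give the factor $(1-\zeta)^{N_H(F)}$. The other factors differ from $1$ by at most $x_f$ or $\zeta X_S$. On average over $\phi$, these are $O_\prec(n^{-c})$ by the degree bound and Lemma \ref{lem:moments}(c). The moment argument of Lemma \ref{lem:moments} also shows that the number of copies of $F$ in $G\cup B$ through a given pair is
\[O_\prec\Big(\max_Jn^{v(F)-v(J)}p^{e(F)-e(J)}\Big),\]
where $J$ ranges over subgraphs of $F$ with an edge. So adding $B$ changes $t(F,x/q)$ by $O_\prec(n^{-c})$. For $F=H$ this uses $n^{v(J)}p^{e(J)}\gtrsim N$, which follows from Lemma \ref{lem:weight}.

(b) Replace $w$ by $\hat w$ one edge at a time. This writes the difference as a bounded sum of terms
\[
e^\ell\avg_\phi b_\phi\big[(1-\vartheta\zeta)^{X_e}-e^{-\vartheta\Lambda_e}\big],\qquad\vartheta=1,
\]
where $e$ is the image of an edge of $F$, and $b_\phi$ is a product of factors $w_g$ or $\hat w_g$ over the other edges. Differentiating $(1-\theta\zeta)^{X_e}e^{-(\vartheta-\theta)\Lambda_e}$ in $\theta$ shows that the bracket equals
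\[
\ell\int_0^\vartheta e^{-(\vartheta-\theta)\Lambda_e}\avg_{A\ni e}\Big[w_B(1-\theta\zeta)^{X_e}-q^{-|B|}x_B(1-\theta\zeta)^{X_e-1}\Big]d\theta,\qquad B=A-e.
\]
Multiply by $b_\phi Q$ and apply \eqref{eq:insert} to the second term. The result has the form required in Lemma \ref{lem:conc}. The copies $A$ that are not free over $\phi(F)$ form an $O(1/n)$ fraction, so consider a free one. In the formula \eqref{eq:add} for $X_e(G\cup B)$, the term $S=B$ equals $1$ and cancels the $-1$ in the exponent. The two coefficients therefore differ by at most a constant times
\[
\sum_{f\in B}x_f+\sum_S\zeta X_S+O_\prec(1/(np)).
\]
Here $S$ ranges over the subsets of $\phi(F)\cup B$ that meet $B$, have at least two pairs, and differ from $A$. The pair $e$ and all pairs in $B$ contain a vertex that is being averaged. By \eqref{eq:star}, Lemma \ref{lem:moments}(c) and the degree bound, the average of this expression over $\phi$ and $A$ is $O_\prec(n^{-c})$. The other hypothesis of Lemma \ref{lem:conc} is \eqref{eq:lip}.

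(c) Repeat this computation with $F$ a single unrooted edge, dividing out the factor $\ell$. The bound $|1-\theta\zeta|\le1$ holds on the segment from $0$ to $\vartheta$. Adding a pair $f$ changes $\ell^{-1}\avg_e(1-\vartheta\zeta)^{X_e}$ by $O(Y_f/(\ell Mp))=O_\prec(1/N)$, and \eqref{eq:lip} handles the other term.

(d) We have $\zeta X_e-\Lambda_e=\ell\avg_{A\ni e}(q^{-|B|}x_B-w_B)$ with $B=A-e$. By \eqref{eq:insert}, \eqref{eq:add}, the degree bound and Lemma \ref{lem:moments}(b), both hypotheses hold with $\eps=\max\{n^{-c},\omega\}$.
\end{proof}

Part (b) says that $\hat w$ nearly solves the mean field equation. The next lemma is deterministic and shows that the constant solution of this equation is stable, for every bounded $\ell$.

\begin{lemma}\label{lem:stability}
For every $C$ there is $\eps_0>0$ with the following property. Let $0\le\ell\le C$ and $1/n\le\eps\le\eps_0$. Suppose that the array $u$ takes values in $[1/C,C]$, that $\avg_e|u_e-1|\le\eps_0^2$, and that
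\[
\big|\log u_e-\ell(1-\langle u\rangle_e)\big|\le\eps\qquad\text{for all }e.
\]
Then $\max_e|u_e-1|=O(\eps)$.
\end{lemma}
\begin{proof}
Call a vertex $j$ typical if $\avg_i|u_{ij}-1|\le\eps_0$. All but an $\eps_0$ fraction of the vertices are typical. Let $i$ be any vertex, let $j$ be typical, and put $D_i=\avg_{j'}u_{ij'}$. In $\langle u\rangle_{ij}$, replacing by $1$ every factor whose pair avoids $i$ costs $O(\eps_0)$. This leaves
\[
u_{ij}=\exp\big(\ell(1-P(D_i))\big)+O(\eps_0),\qquad P(D):=\frac1{2r}\sum_{s=1}^v d_sD^{d_s-1}.
\]
Averaging over $j$ gives the same equation with $D_i$ on the left. The exponential is nonincreasing in $D_i$ and equals $1$ at $D_i=1$, so $D_i=1+O(\eps_0)$. Hence $\avg_j|u_{ij}-1|=O(\eps_0)$ for every $i$. It follows that $\langle u\rangle_e$, and then $u_e$, is $1+O(\eps_0)$ for every $e$.

Now put $y=u-1$, with row averages $\bar y_i$ and overall average $\bar y$. A random copy through $ij$ has on average $a$ further edges at each of $i$ and $j$. Linearizing the equation gives
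\[
y_{ij}+\ell\big(a\bar y_i+a\bar y_j+(r-1-2a)\bar y\big)=O(\|y\|_\infty^2+\eps).
\]
Averaging over both indices bounds $(1+(r-1)\ell)\bar y$ by the right side. Averaging over $j$ then bounds $(1+a\ell)\bar y_i$. Thus $\|y\|_\infty=O(\|y\|_\infty^2+\eps)$, and the quadratic term is absorbed if $\eps_0$ is small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Lemma \ref{lem:replace}(b) gives $\log\hat w_e=\ell(1-\langle\hat w\rangle_e)+O_\prec(n^{-c})$ for all $e$. Fix $\eps>0$. By Lemma \ref{lem:global} and Lemma \ref{lem:replace}(a),(b), w.o.p.
\[
\big|\avg_e\hat w_e-1\big|\le\eps\qquad\text{and}\qquad \avg_e\hat w_e\langle\hat w\rangle_e=t(H,\hat w)\ge1-\eps.
\]
Multiplying the equation by $\hat w_e$ and averaging gives $\avg_e\hat w_e\log\hat w_e\le O(\eps)$. So $\avg_eh(\hat w_e)=O(\eps)$, and hence $\avg_e|\hat w_e-1|=O(\sqrt\eps)$. For small $\eps$, Lemma \ref{lem:stability} yields $\hat w_e=1+O_\prec(n^{-c})$. Lemma \ref{lem:replace}(b) transfers this to $t(F,w)$.
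\end{proof}

Together with Lemma \ref{lem:replace}(a), the proposition gives
\begin{equation}\label{eq:mean}
\E X=(1+O(n^{-c}))\,T_0(\beta).
\end{equation}

\section{Expansion to all orders}\label{sec:expansion}
We now improve \eqref{eq:mean} to arbitrary precision.

\begin{proposition}\label{prop:expansion}
For every fixed graph $F$ and every $K$ there is $R\in\cR$, depending only on $F,K,H,\delta$, such that $\rho(F):=\E[q^{-|F|}x_F]=R+O(n^{-K})$.
\end{proposition}

The key estimate is that separate pendant pieces each contribute their own factor $n^{-c}$ to a centered moment. For a pair $e\notin F$, let $\nu_e(F)$ be the number of copies through $e$ in $F+e$.

\begin{lemma}\label{lem:decay}
Fix a graph $F$ on a vertex set $V\subseteq[n]$, a set $E$ of non-edges of $F$ inside $V$, and $e\in E$. For $i\le J$, let $A_i$ be a copy that is free at some $e_i\in E$ over $V$ and all the other $A_j$. Put $B_i=A_i-e_i$, and let $c_i(S)$, for $S\subseteq B_i$, be constants with $\sum_Sc_i(S)=0$. Then, uniformly in $\theta\in[0,1]$,
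\[
\sum_{S_1,\dots,S_J}\prod_ic_i(S_i)\;\E\Big[q^{-|F'|}x_{F'}\,(1-\theta\zeta)^{X_e-\nu_e(F')}\prod_{f\in E}(1-x_f)\Big]=O(n^{-cJ}),
\]
where $F'=F\cup S_1\cup\dots\cup S_J$. The constant $c$ does not depend on $F$ or $J$.
\end{lemma}
\begin{proof}
Apply \eqref{eq:insert} with $B=F'$. By \eqref{eq:add}, the exponent $X_e-\nu_e(F')$ becomes the sum of $X_{S+e}$ over those $S\subseteq F'$ for which $S+e$ is not a copy. Collect all factors indexed by subsets of $F$, together with $\prod_{f\in E}(1-x_f)$, into a bounded variable $\Omega$. Up to $O(n^{-\infty})$, the expectation is then
\[
\E\Big[\Omega\prod_iw_{S_i}\prod_b(1-b)\Big].
\]
Here $b$ runs over \emph{collision variables} with values in $[0,1]$. Each has a support $S\subseteq F'$ with $S\not\subseteq F$ and $|S|\le r$, and is of one of three kinds:
\begin{itemize}
\item $b=x_f$, where $S=\{f\}$;
\item $b=1-(1-\zeta)^{X_S}\le\zeta X_S$, where $|S|\ge2$;
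\item $b=1-(1-\theta\zeta)^{X_{S+e}}\le\zeta X_{S+e}$, where $S+e$ is not a copy.
\end{itemize}
Suppose the support of $b$ meets $B_i$. Average over the positions of the new vertices of $A_i$, keeping all other vertices fixed. By \eqref{eq:star}, Lemma \ref{lem:moments}(c) and the degree bound,
\begin{equation}\label{eq:collision}
(1-x_{e_i})\avg b\prec n^{-c}.
\end{equation}

Expand $\prod(1-b)$ as a signed sum over families $\mathcal B$ of collision variables. Fix $\mathcal B$, and let $I$ be the set of indices $i$ for which some support in $\mathcal B$ meets $B_i$. The family occurs exactly when its supports lie in $F'$, which places no condition on $S_i$ for $i\notin I$. So the total contribution of $\mathcal B$ is
\[
\E\Big[\Omega\,\Omega_I\prod_{b\in\mathcal B}b\ \prod_{i\notin I}\xi_i\Big],\qquad \xi_i:=\sum_Sc_i(S)w_S,
\]
where $\Omega_I$ is bounded and involves only the copies $A_i$ with $i\in I$. The measure $\mu$ is invariant under permutations of $[n]$. We may therefore average this expression over all positions of the new vertices.

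Average first over the copies with $i\notin I$. If they were placed independently, the average of $\prod\xi_i$ would factor. Each factor would be $O_\prec(n^{-c})$, by Proposition \ref{prop:local} and $\sum_Sc_i(S)=0$. To make all the vertices distinct, use inclusion--exclusion over the events that a new vertex coincides with another new vertex or with a fixed one. A term that constrains $j$ of the copies has probability $O(n^{-j/2})$, and the other copies still factor. Hence this average is $O_\prec(n^{-c(J-|I|)})$.

Now take absolute values. We can choose $b_1,\dots,b_j\in\mathcal B$ with $j\ge|I|/r$ such that each meets some $B_i$ not met by the earlier ones. Bound the remaining variables by $1$, and apply \eqref{eq:collision} to $b_j,\dots,b_1$ in this order. The factors $1-x_{e_i}$ are supplied by $\Omega$. This gains $O_\prec(n^{-c|I|/r})$, and the lemma follows after decreasing $c$.
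\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:expansion}]
Alongside $\rho(F)$ we track the quantities
\[
g_e(F;\theta):=e^{\theta\ell}\,\E\big[q^{-|F|}x_F(1-x_e)(1-\theta\zeta)^{X_e-\nu_e(F)}\big],\qquad e\notin F,\quad \theta\in[0,1],
\]
where we include the ends of $e$ among the vertices of $F$. We call $\rho(F)$ and $g_e(F;\theta)$ \emph{moments}. They are bounded by \eqref{eq:dom}, and they depend only on isomorphism types.

Fix $c$ small enough for all the preceding estimates and for $q=O(n^{-c})$. Say that a quantity is \emph{known to order $j$} if it equals a fixed element of $\cR[\theta]$ plus $O(n^{-cj})$. All moments are known to order $0$. We assume that all moments are known to order $j$ and prove that they are known to order $j+1$.

Write $U\equiv U'$ if $U-U'$ is known to order $j+1$. This relation is preserved by integration in $\theta$ and by multiplication by bounded elements of $\cR[\theta]$. By the induction hypothesis, a moment times an element of $\cR[\theta]$ of size $O(n^{-c})$ is $\equiv0$.

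\smallskip\noindent\emph{Step 1: a recursion.} Differentiating, and writing $B=A-e$, we have
\[
\partial_\theta g_e(F)=\ell g_e(F)-\sum_{A\ni e,\ B\not\subseteq F}\zeta q^{|B\setminus F|}(1-\theta\zeta)^{\nu_e(F\cup B)-\nu_e(F)-1}g_e(F\cup B).
\]
Group the copies $A$ by isomorphism type over $F+e$. The number of each type is a polynomial in $n$. No copy in the sum is covered, so by Lemma \ref{lem:weight} those that are not free contribute $\equiv0$. For a free copy, the power of $1-\theta\zeta$ is $1$ in case (A) by Lemma \ref{lem:nonew}, and is $1+O(n^{-c})$ in case (B). Therefore
\[
\partial_\theta g_e\equiv\ell\,\cD g_e,\qquad\text{where}\quad(\cD g)(F):=g(F)-\avg_{A\text{ free at }e}g\big(F\cup(A-e)\big).
\]
The average here is a fixed rational combination of finitely many types. Apply Lemma \ref{lem:decay} with $E=\{e\}$, $c_i(\emptyset)=1$ and $c_i(B_i)=-1$. It shows that $\cD^Jg_e(F)=O(n^{-cJ})$. Take $J=j+1$ and integrate $J$ times. Since $g_e(F;0)=\rho(F)-q\rho(F+e)\equiv\rho(F)$, we obtain
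\begin{equation}\label{eq:g}
g_e(F;\theta)\equiv\sum_{i<J}\frac{(\theta\ell)^i}{i!}\cD^i\rho(F).
\end{equation}
So it suffices to prove that $\rho(F)\equiv0$ for every $F$. By \eqref{eq:insert} with $B=\{e\}$,
\begin{equation}\label{eq:rho}
\rho(F+e)\equiv(1-\zeta)^{\nu_e(F)}g_e(F;1)\equiv(1-\zeta)^{\nu_e(F)}\sum_{i<J}\frac{\ell^i}{i!}\cD^i\rho(F).
\end{equation}

\smallskip\noindent\emph{Step 2: centering.} In case (A), call a graph \emph{clean} if it contains no copy of $H$. In case (B), call every graph clean. If $F+e$ is clean, the factor $(1-\zeta)^{\nu_e(F)}$ in \eqref{eq:rho} may be dropped. Put
\[m(F):=\E\prod_{f\in F}(x_f/q-1).\]
Let $F$ be clean and $e\in F$. Taking the alternating sum of \eqref{eq:rho} over the subgraphs of $F-e$ gives
\begin{equation}\label{eq:m}
m(F)\equiv\sum_{1\le i<J}\frac{(-\ell)^i}{i!}\avg_{A_1,\dots,A_i}\ \sum_{\substack{\emptyset\ne S_s\subseteq A_s-e\\ s=1,\dots,i}}m\big((F-e)\cup S_1\cup\dots\cup S_i\big),
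\end{equation}
where the $A_s$ are free at $e$ over $F$ and over each other. We may increase $J$ if necessary so that $J\ge2$. The graphs on the right have at least $|F|$ edges, and they are clean by Lemma \ref{lem:nonew}.

\smallskip\noindent\emph{Step 3: large clean graphs.} Let $F$ be clean with $|F|\ge J$. Apply \eqref{eq:m} in turn to every edge of $F$. This expresses $m(F)$ through finitely many terms $m(S_1\cup\dots\cup S_i)$ with $i\ge J$, where the $S_s$ are nonempty parts of separate free copies at edges of $F$. Inserting $\prod_{f\in F}(1-x_f)$ into such an expectation changes it by $\equiv0$. After this insertion it is $O(n^{-cJ})$, by Lemma \ref{lem:decay} applied to the empty graph on $V(F)$, with $E=F$ and $\theta=0$. Hence $m(F)\equiv0$.

\smallskip\noindent\emph{Step 4: all clean graphs.} We use downward induction on $|F|\ge1$. In \eqref{eq:m}, only the terms with $i=1$ and $|S_1|=1$ remain. Write $e=uu'$. Let $F_u$, $F_{u'}$ and $F_\circ$ be obtained from $F-e$ by adding a pendant edge at $u$, a pendant edge at $u'$, and an isolated edge, respectively. Then
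\[
m(F)+\ell\big(a\,m(F_u)+a\,m(F_{u'})+(r-1-2a)\,m(F_\circ)\big)\equiv0.
\]
If $F$ has an isolated edge, take it to be $e$. All four graphs then have the same moment, so $(1+(r-1)\ell)\,m(F)\equiv0$. If $F$ has a leaf $u'$, take $e$ to be its edge. Then $m(F_u)=m(F)$, while $F_{u'}$ and $F_\circ$ have isolated edges, so $(1+a\ell)\,m(F)\equiv0$. For general $F$, the three new graphs all have leaves. In each case $m(F)\equiv0$. It follows that $\rho(F)=\sum_{F'\subseteq F}m(F')\equiv0$ for every clean $F$.

\smallskip\noindent\emph{Step 5: the remaining graphs.} These occur only in case (A), and we induct on the number of copies of $H$. Apply \eqref{eq:rho} with $e$ an edge of such a copy. By Lemma \ref{lem:nonew}, all graphs on the right have fewer copies.
\end{proof}

We now define $T:=N_H(K_n)q^rR$, where $R$ is given by Proposition \ref{prop:expansion} with $F=H$ and $K=v+1$. We have $\partial_\beta\log Z=-\E\tilde X=-\E X+O(n^{-\infty})$ and $Z(p,0)=1$. Consequently
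\begin{equation}\label{eq:Z}
\log Z(p,\beta)=-\int_0^\beta T(b)\,db+O(1/n)\qquad\text{for }0\le\beta\le\beta_1.
\end{equation}

\section{Proof of the main theorem}\label{sec:main}
We first extract a central limit theorem from \eqref{eq:Z}.

\begin{lemma}\label{lem:clt}
The equation $T(\beta)=k$ has a unique solution in $[0,\beta_1]$, and it satisfies $\beta\asymp\omega$. For this $\beta$, the law of $(X-k)/\sigma$ under $\mu$ converges to the standard Gaussian.
\end{lemma}
\begin{proof}
By \eqref{eq:mean}, $T-T_0=O(\bar Xn^{-c})$. Regard this difference as a function of $\ell\in[0,\ell_1]$, where $\ell_1$ corresponds to $\beta_1$. Since $q=ze^{-\ell}$ and $\zeta=\ell e^{(r-1)\ell}/(\Delta z^{r-1})$, it lies in a finite-dimensional space of analytic functions that does not depend on $n$.

On such a space, $\sup_{[0,\ell_1]}|f'|\lesssim\ell_1^{-1}\sup_{[0,\ell_1]}|f|$ uniformly for bounded $\ell_1$. Indeed, a basis with distinct orders of vanishing at $0$ converges in $C^1$, after rescaling, to distinct monomials as $\ell_1\to0$. Compactness handles the other values of $\ell_1$.

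As $d\ell/d\beta\lesssim\ell_1/\omega$, we conclude that $T'=-\sigma^2(1+O(n^{-c}))$ on $[0,\beta_1]$. So the solution is unique, and its distance from each endpoint is of order $\omega\gg1/\sigma$. For fixed real $u$, \eqref{eq:Z} gives
\[
\log\E e^{u(\tilde X-k)/\sigma}=\int_{\beta-u/\sigma}^\beta(T(b)-k)\,db+o(1)\longrightarrow\frac{u^2}2.\qedhere
\]
\end{proof}

Fix this $\beta$ from now on, and put $\kappa_e=\omega X_e$ and $\bar\kappa=\avg_e\kappa_e$. Far above the window, every edge changes $X$ by nearly the same amount. The next lemma shows that these amounts are not too close to each other.

\begin{lemma}\label{lem:spread}
Suppose $\omega\le n^{-c'}$ for some fixed $c'>0$. Then w.o.p.\ $\bar\kappa\asymp1$ and $\max_e|\kappa_e-\bar\kappa|=o(1)$. Moreover, for every $\eps>0$, w.o.p.
\[\avg_e(\kappa_e-\bar\kappa)^2\ge n^{-\eps}/(np).\]
\end{lemma}
\begin{proof}
The first claims follow from Lemma \ref{lem:replace}(d) and Proposition \ref{prop:local}. For a vertex $u$, put
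\[
D_u=\avg_{e\ni u}\kappa_e-\bar\kappa,\qquad S_u=\sum_{f\ni u}\big(x_f-q(1-x_f)w_f\big).
\]
Let $\|D\|^2=\avg_uD_u^2$. This is at most the variance in the statement, so it suffices to bound it from below.

Write $\nabla_fQ=Q(G)-Q(G-f)$, which vanishes unless $f\in G$. By \eqref{eq:insert},
\begin{equation}\label{eq:parts}
\E[S_uQ]=\E\sum_{f\ni u}\nabla_fQ+O(n^{-\infty}).
\end{equation}
Lemma \ref{lem:moments}(a) gives $\nabla_fS_u\prec1$. Taking $Q=S_u^{2j-1}$ as in Lemma \ref{lem:conc}, we get $S_u\prec\sqrt{np}$.

Let $1/(np)\le y\le1$, and let $\varphi=\min\{1,(2-\|D\|/y)_+\}$. Apply \eqref{eq:parts} to $Q=D_u\varphi$ and sum over $u$:
\[
\E\Big[\varphi\sum_uS_uD_u\Big]=\E\Big[\varphi\sum_u\sum_{f\ni u}\nabla_fD_u\Big]+\E\sum_u\sum_{f\ni u}D_u(G-f)\,\nabla_f\varphi+O(n^{-\infty}).
\]
The integrand on the left is $O_\prec(ny\sqrt{np})$, and it vanishes unless $\|D\|\le2y$.

For the first term on the right, note that $\sum_f\nabla_f\kappa_e=(r-1)\kappa_e$. Since $H$ is connected, the pairs $f$ adjacent to $e$ contribute at least $\kappa_e$ to this sum. Hence
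\[
\sum_u\sum_{f\ni u}\nabla_fD_u\ge\bar\kappa\Big(\frac n2-2(r-1)\Big),
\]
which is $\gtrsim n$ w.o.p.

For the second term, $\sum_e|\nabla_f\kappa_e|\prec1/p$ implies $\sum_u|\nabla_fD_u|\prec1/(np)$. So $\nabla_f\varphi\prec1/(n^{3/2}py)$, and w.o.p.\ $\nabla_f\varphi=0$ unless $\|D\|\le3y$. On the latter event, $\sum_u\sum_{f\ni u}x_f|D_u(G-f)|\prec n^2py$. The second integrand is therefore $O_\prec(\sqrt n)$. Altogether,
\[
\mu(\|D\|\le y)\le n^{o(1)}\big(y\sqrt{np}+n^{-1/2}\big)\,\mu(\|D\|\le3y)+O(n^{-\infty}).
\]
Start from $y^2=n^{-\eps}/(np)$ with $\eps$ small, and iterate any fixed number of times.
\end{proof}

\begin{lemma}\label{lem:fourier}
For fixed $L,R\ge1$,
\[
\int_{R/\sqrt N\le|\tau|\le\min\{L,\pi/\omega\}}\big|\E e^{i\tau\omega X}\big|\,d\tau\le\frac{O(1/R)+o(1)}{\sqrt N},
\]
where the implicit constant does not depend on $R$.
\end{lemma}
\begin{proof}
We may take $\tau>0$. Put $\xi=\tau\omega$, $\psi=e^{i\xi X}$ and $\pi_e=q(1-x_e)w_e$, and let
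\[
V=\sum_e\big[x_e(1-e^{-i\xi X_e})+\pi_e(1-e^{i\xi X_e})\big],\qquad U(\tau)=\sum_eqw_e(1-\cos\xi X_e).
\]
Then $\operatorname{Re}V\ge U\ge0$. Applying \eqref{eq:insert} to the terms with $x_e$ gives
\[
\E[\psi VQ]=\E\sum_e\pi_e(e^{i\xi X_e}-1)\,\psi\,\big(Q(G+e)-Q(G)\big)+O(n^{-\infty}).
\]
Take $Q=1/(1+V)$, so that $\E\psi=\E[\psi Q]+\E[\psi VQ]$. The function $j\mapsto(1-\zeta)^j(1-e^{i\xi j})$ is $O(\xi)$-Lipschitz on the nonnegative integers. Hence $|V(G+e)-V(G)|\lesssim\tau Y_e$, and so
\[|Q(G+e)-Q(G)|\lesssim\tau Y_e(1+Y_e)/(1+U)^2.\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:char}
|\E\psi|\lesssim\E\Big[\frac1{1+U}+\frac{\tau\sqrt\Gamma}{(1+U)^{3/2}}\Big]+O(n^{-\infty}),\qquad \Gamma:=p\sum_eY_e^2(1+Y_e)^2.
\end{equation}
Lemma \ref{lem:moments}(a) gives $\E\Gamma=O(N)$. It remains to bound $U$ from below.

Apply Lemma \ref{lem:replace}(c) with $\vartheta=1$ and with $1-\vartheta\zeta=(1-\zeta)e^{i\xi}$. Since $\Lambda_e=\ell(1+O_\prec(n^{-c}))$ and $Mq\ell\asymp N$, we get
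\begin{equation}\label{eq:U}
U(\tau)=Mq\operatorname{Re}\Big[1-\exp\Big(\frac{\ell(1-\zeta)}\zeta(e^{i\xi}-1)\Big)\Big]+O_\prec(Nn^{-c}).
\end{equation}
Bounding the exponential by its modulus shows that the main term is $\gtrsim N\omega\tau^2$. If $\omega\to0$, the exponent is $i\tau\ell\omega/\zeta+o(1)$ with $\ell\omega/\zeta\asymp1$. In either case there is a small constant $\tau_0$ such that w.o.p.\ $U(\tau)\gtrsim N$ for each $\tau\in[\tau_0/2,\tau_0]$.

For integers $j$ we have $U(j\tau)\le j^2U(\tau)$. It follows that w.o.p.\ $U(\tau)\gtrsim N\tau^2$ for each $\tau\le\tau_0$. By \eqref{eq:char}, $|\E\psi|\lesssim1/(N\tau^2)$ in this range, which contributes $O(1/(R\sqrt N))$ to the integral.

For $\tau\ge\tau_0$, fix a sufficiently small $c'>0$. If $\omega\ge n^{-c'}$, then \eqref{eq:U} gives $U\ge N^{3/4}$ w.o.p., so $|\E\psi|=O(N^{-5/8})$. If $\omega<n^{-c'}$, then $N\asymp n^2p$, and by Lemma \ref{lem:spread} the following holds w.o.p.\ for all $\tau\in[\tau_0,L]$ simultaneously:
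\[
U(\tau)\gtrsim N\avg_e\operatorname{dist}(\tau\kappa_e,2\pi\mathbb Z)^2\gtrsim N\operatorname{dist}(\tau\bar\kappa,2\pi\mathbb Z)^2+U_0,\qquad U_0:=n^{1-\delta/4}.
\]
Integrating \eqref{eq:char} inside the expectation gives $O\big((NU_0)^{-1/2}+U_0^{-1}\big)$. This is $o(N^{-1/2})$, because $N\le n^{2-\delta}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By the definition of $\mu$,
\[
\PP(\LT_p(H,\eta))=Z(p,\beta)\,e^{\beta k}\;\E\big[e^{-\beta(k-\tilde X)}\mathbf 1_{X\le k}\big].
\]
In view of \eqref{eq:Z} and Lemma \ref{lem:global}, it suffices to prove that
\begin{equation}\label{eq:goal}
\E\big[e^{-\beta(k-X)}\mathbf 1_{X\le k}\big]=\frac{1+o(1)}{\zeta\sigma\sqrt{2\pi}}.
\end{equation}
Pass to a subsequence on which $\omega$ and $\beta/\omega$ converge. Recall from \eqref{eq:scales} that $\omega\sigma\asymp\sqrt N$.

Suppose first that $\omega$ has a positive limit. Apply Fourier inversion on $\mathbb Z$, using Lemma \ref{lem:clt} for $|\tau|\le R/\sqrt N$ and Lemma \ref{lem:fourier} for the remaining frequencies. Letting $R\to\infty$ gives
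\[
\sigma\sqrt{2\pi}\,\mu(X=k-j)=e^{-j^2/(2\sigma^2)}+o(1)\qquad\text{uniformly in }j\in\mathbb Z.
\]
Since $\sum_{j\ge0}e^{-\beta j}=1/\zeta$, this proves \eqref{eq:goal}. The case $j=0$ proves the assertion about $\PP(X=k)$.

Suppose now that $\omega\to0$. We use the smoothing argument of Stone \cite{Stone}. If $g$ is integrable and continuous with compactly supported Fourier transform, the same two lemmas give
\[
\omega\sigma\sqrt{2\pi}\;\E\,g\big(\omega(k-X)\big)\longrightarrow\int g.
\]
For $b>0$, the function $e^{-bx}\mathbf 1_{x\ge0}$ has majorants and minorants of this kind whose integrals are arbitrarily close to $1/b$ \cite{GV}. So the limit holds for it as well. By monotonicity in $b$ we may take $b=\beta/\omega$. This proves \eqref{eq:goal}, since $\beta\sim\zeta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:structure}]
By Lemma \ref{lem:replace}(a) and Proposition \ref{prop:local}, the stated estimate holds w.o.p.\ under $\mu$. By \eqref{eq:goal}, the law of $G_\LT$ has density $O(\sqrt N)$ with respect to $\mu$.
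\end{proof}

\section{Discussion: computing the expansion}\label{sec:discussion}
The proof of Proposition \ref{prop:expansion} is an algorithm for $T$. As an illustration, which is not used above, we record its first two rounds for $H=K_3$. Here $a=1$, and every small coefficient in the recursion is $O(q)$, so each round gains a factor $q$.

The first round gives $\rho(F)=(1-\zeta)^{N_H(F)}+O(q)$. Let $d_{uu'}$ denote the codegree of two vertices in $F$. For triangle-free $F$, the second round gives
\[
\rho(F)=1+\alpha|F|+q\sum_{\{u,u'\}}\Big((1-\zeta)^{d_{uu'}}-1+\frac{\zeta\ell}{1+\ell}\,d_{uu'}\Big)+O(q^2),
\]
where
\[
\alpha=-\frac q{1+2\ell}\Big(1+\frac{2\zeta\ell^2}{1+\ell}-\frac{\zeta^2\ell^2}2\Big).
\]
Adding the missing edge to a path of length two yields \eqref{eq:triangle}. Integrating, we obtain
\[
\log Z=M\log(1-p)+Mq\Big(1+\frac{2\ell}3\Big)-\frac{n^2q^2}4-\frac n2\Big(\log(1+\ell)-\ell+\frac{\ell^2}2\Big)+\frac{n\zeta\ell^3}{24}+O(n^2q^3).
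\]
The first two terms are the mean field prediction. The logarithm reflects the fluctuations of the $n$ degrees.

The elements of $\cR$ are regular for all $\ell\ge0$, so the expansion shows no trace of the transition at $\eta_c$. This agrees with the first order nature of that transition \cite{Chin26}. Below $\eta_c$, one would have to expand around a nonconstant minimizer. The main missing input is an analog of Lemma \ref{lem:stability} for that minimizer. The equation for a single vertex then has several solutions, so one must also determine which of them actually occur.

\begin{thebibliography}{99}
\bibitem{BR} R. R. Bahadur and R. Ranga Rao, \emph{On deviations of the sample mean}, Ann. Math. Statist. \textbf{31} (1960), 1015--1027.
\bibitem{BG} G. Borot and A. Guionnet, \emph{Asymptotic expansion of $\beta$ matrix models in the one-cut regime}, Comm. Math. Phys. \textbf{317} (2013), 447--483.
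\bibitem{Cha} S. Chatterjee, \emph{Stein's method for concentration inequalities}, Probab. Theory Related Fields \textbf{138} (2007), 305--321.
\bibitem{CD} S. Chatterjee and P. S. Dey, \emph{Applications of Stein's method for concentration inequalities}, Ann. Probab. \textbf{38} (2010), 2443--2485.
\bibitem{CV} S. Chatterjee and S. R. S. Varadhan, \emph{The large deviation principle for the Erd\H{o}s--R\'enyi random graph}, European J. Combin. \textbf{32} (2011), 1000--1017.
\bibitem{Chen} L. H. Y. Chen, \emph{Poisson approximation for dependent trials}, Ann. Probab. \textbf{3} (1975), 534--545.
\bibitem{Chin23} B. Chin, \emph{Structure of lower tails in sparse random graphs}, arXiv preprint, 2023.
\bibitem{Chin26} B. Chin, \emph{A first order phase transition for lower tails in sparse random graphs}, arXiv:2610.27457.
\bibitem{GV} S. W. Graham and J. D. Vaaler, \emph{A class of extremal functions for the Fourier transform}, Trans. Amer. Math. Soc. \textbf{265} (1981), 283--302.
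\bibitem{HL} D. Huang and S. Li, \emph{The lower tail of triangle counts in sparse random graphs}, arXiv:2610.32879.
\bibitem{JW} S. Janson and L. Warnke, \emph{The lower tail: Poisson approximation revisited}, Random Structures Algorithms \textbf{48} (2016), 219--246.
\bibitem{JPPS} M. Jenssen, W. Perkins, A. Potukuchi, and M. Simkin, \emph{Lower tails for triangles inside the critical window}, arXiv:2411.18563.
\bibitem{JPPS2} M. Jenssen, W. Perkins, A. Potukuchi, and M. Simkin, \emph{Non-existence probabilities and lower tails in the critical regime via Belief Propagation}, arXiv:2604.04652.
\bibitem{KS} G. Kozma and W. Samotij, \emph{Lower tails via relative entropy}, Ann. Probab. \textbf{51} (2023), 665--698.
\bibitem{KP} M. Kwan and H. T. Pham, \emph{Nonlinear lower-tail large deviations at criticality}, arXiv:2610.10233.
\bibitem{LPY} J. Lintott, W. Perkins, and C. Yap, \emph{Local large deviations for triangles in sparse random graphs}, arXiv:2609.21890.
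\bibitem{MNPS} F. Mousset, A. Noever, K. Panagiotou, and W. Samotij, \emph{On the probability of nonexistence in binomial subsets}, Ann. Probab. \textbf{48} (2020), 493--525.
\bibitem{SW} D. Stark and N. Wormald, \emph{The probability of non-existence of a subgraph in a moderately sparse random graph}, Combin. Probab. Comput. \textbf{27} (2018), 672--715.
\bibitem{Stone} C. Stone, \emph{A local limit theorem for nonlattice multi-dimensional distribution functions}, Ann. Math. Statist. \textbf{36} (1965), 546--551.
\bibitem{Wor} N. C. Wormald, \emph{The perturbation method and triangle-free random graphs}, Random Structures Algorithms \textbf{9} (1996), 253--269.
\bibitem{Zhao} Y. Zhao, \emph{On the lower tail variational problem for random graphs}, Combin. Probab. Comput. \textbf{26} (2017), 301--320.
\end{thebibliography}

\end{document}
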